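\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\phi{\varphi}
\def\ov{\overline}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{exple}{Example}

\begin{document}
\title{Compact real hypersurfaces with many automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smoothly bounded domain in $\C^2$ with noncompact automorphism group is biholomorphic to $\{|w|^2+|z|^{2m}<1\}$. Neither pseudoconvexity nor any condition on the type is assumed. This settles the conjectures of Greene--Krantz and of Bedford--Pinchuk in dimension two. In every dimension, we prove the Bedford--Pinchuk conjecture for all smooth boundaries without analytic discs, and so for all real-analytic boundaries. The main tools are a boundary regularity theorem for complete vector fields and a normal form at a parabolic fixed point.
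\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a smooth real hypersurface bounding a domain $\Omega\Subset\C^N$, $N\ge2$. By a theorem of H.~Cartan, the biholomorphic self-maps of $\Omega$ form a Lie group $\Aut(\Omega)$, which is noncompact exactly when some orbit accumulates at a point of $M$.

A hypersurface is expected to have few automorphisms unless it is one of a short list of models. For germs in $\C^2$, Ebenfelt, Lamel and Zaitsev \cite{ELZ} gave conditions on low order invariants, at points of finite or infinite type, which force the stability group to be finite. They also exhibited germs of infinite type with noncompact stability group. Two conjectures say what should happen when $M$ is compact (see the survey \cite{IK}). The conjecture of Greene and Krantz \cite{GK} states that an orbit can accumulate only at a point of finite type. The conjecture of Bedford and Pinchuk \cite{BP2,BP3} states that $\Aut(\Omega)$ is compact unless $\Omega$ is biholomorphic to a polynomial ellipsoid.

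In this paper we prove both conjectures in $\C^2$ (Theorem~\ref{T:two}). We also prove both in $\C^N$ when $M$ contains no analytic disc (Theorem~\ref{T:N}), which includes every real-analytic $M$. The case of a boundary in $\C^N$, $N\ge3$, that contains discs is not treated here.

Let us recall the closest earlier work. An orbit accumulating at a strictly pseudoconvex point characterizes the ball (Wong \cite{Wo}, Rosay \cite{Ro}). Bedford and Pinchuk obtained the classification for real-analytic boundaries in $\C^2$, first with pseudoconvexity \cite{BP1} and then without it \cite{BP4}. In higher dimensions they treated domains of finite type that are convex \cite{BP3}, or pseudoconvex with Levi corank at most one \cite{BP2}. Zimmer treated convex domains whose orbits accumulate on two different complex faces \cite{Z1}, and described the group for pseudoconvex domains of finite type with two accumulation points \cite{Z2}. For points of infinite type in $\C^2$ under additional hypotheses, see Kim and Krantz \cite{KK} and the preprint \cite{Kr}.

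As in the work of Bedford and Pinchuk, we produce a parabolic vector field by rescaling, and then study it at a fixed point on $M$. In our setting, however, automorphisms are not known to extend to $M$, and there is no model domain to which the rescaling is known to converge. We deal with the first difficulty by a regularity theorem for vector fields that holds on every smoothly bounded domain (Theorem~\ref{T:reg}). We deal with the second by reading the model off the vector field instead of the hypersurface (Theorem~\ref{T:key}).

The paper is arranged as follows. The results are stated in Section~\ref{S:main}. Section~\ref{S:reg} contains a Harnack inequality for discs and the regularity theorem. In Section~\ref{S:pos} we construct the vector field and its fixed point. The normal form is obtained in Section~\ref{S:nf}. The example in Section~\ref{S:ex} shows that the last step of the normalization is global in nature.

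\section{Main results}\label{S:main}

Throughout, $\Omega\subset\C^N$ is a bounded domain with $C^\infty$ boundary $M$, and $\Delta$ is the unit disc. An \emph{analytic disc in $M$} is the image of a nonconstant holomorphic map $\Delta\to M$.

\begin{defin}
A \emph{polynomial ellipsoid} is a domain
\[
\cE=\{(z,w)\in\C^{N-1}\times\C:\ |w|^2+P(z)<1\},\qquad P(z)=\sum c_{\alpha\beta}z^\alpha\bar z^\beta ,
\]
where $P(z)>0$ for $z\ne0$, and the sum runs over the multi-indices with $\sum\alpha_j/m_j=\sum\beta_j/m_j=1$, for some positive integers $m_j$.
\end{defin}

The substitution
\begin{equation}\label{E:cayley}
\omega=i\,\frac{1+w}{1-w},\qquad \xi_j=\frac{z_j}{(1-w)^{1/m_j}}
\end{equation}
maps $\cE$ onto $\{\imag\omega>P(\xi)\}$, so $\Aut(\cE)$ is noncompact. We say that $\Omega$ is \emph{equivalent} to $\cE$ if there is a biholomorphism $\Omega\to\cE$ that extends to a diffeomorphism of the closures.

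\begin{thm}\label{T:two}
Let $\Omega\subset\C^2$ be a bounded domain with smooth boundary. If $\Aut(\Omega)$ is noncompact, then $\Omega$ is equivalent to $\{|w|^2+|z|^{2m}<1\}$ for some positive integer $m$.
\end{thm}

\begin{thm}\label{T:N}
Let $\Omega\subset\C^N$ be a bounded domain whose boundary is smooth and contains no analytic disc. If $\Aut(\Omega)$ is noncompact, then $\Omega$ is equivalent to a polynomial ellipsoid.
\end{thm}

A compact real-analytic hypersurface in $\C^N$ contains no analytic disc \cite{DF} and is therefore of finite type. So Theorem~\ref{T:N} covers all real-analytic boundaries, and in both theorems every point of $M$ turns out to be of finite type. In particular, a single point of infinite type on a smooth boundary in $\C^2$ makes $\Aut(\Omega)$ compact.

\begin{exple}
For $N\ge3$ the domains in Theorem~\ref{T:N} need not be pseudoconvex. If $P=|z_1|^4+|z_2|^4-|z_1z_2|^2$, the Levi form of $\partial\cE$ is negative on $\partial/\partial z_2$ at the points with $z_2=0\ne z_1$.
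\end{exple}

We now state the two technical results. Fix a defining function $r$ with $0<r<1$ in $\Omega$ and put $\theta=2i\partial r$, so that $dr(v)=\imag\theta(v)$ for $v\in\C^N$. We identify a holomorphic vector field $X$ with a map into $\C^N$, and write $T_\zeta$ for the flow of $\dot z=X(z)$. We say that $X$ has \emph{polynomial growth} if $|X|\lesssim r^{-C}$, and that $X$ is \emph{smooth} if it is $C^\infty$ on $\ov\Omega$. Here and below $c,C$ are positive constants that may change from line to line, and $A\lesssim B$ means $A\le CB$.

\begin{defin}
The field $X$ is \emph{complete} if $T_t\in\Aut(\Omega)$ is defined for all real $t$. It is \emph{positive} if $X\not\equiv0$ and $T_\zeta\colon\Omega\to\Omega$ is defined whenever $\imag\zeta\ge0$.
\end{defin}

\begin{thm}\label{T:reg}
On a bounded domain with smooth boundary, every complete holomorphic vector field of polynomial growth is smooth.
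\end{thm}

\begin{thm}\label{T:key}
Let $X$ be a smooth positive vector field on $\Omega$, and let $q\in M$. Assume that $X(q)=0$, that $dX(q)=0$, and that no analytic disc in $M$ passes through $q$. Then $\Omega$ is equivalent to a polynomial ellipsoid.
\end{thm}

Theorems~\ref{T:two} and~\ref{T:N} follow from Theorem~\ref{T:key} together with Propositions~\ref{P:two} and~\ref{P:N}, respectively, which provide $X$ and $q$.

\section{Discs and boundary regularity}\label{S:reg}

\subsection{A Harnack inequality}
For a bounded open set $D$ and $x\in D$, let $d_D(x)$ be the boundary distance of $x$ in the envelope of holomorphy of its component. We use the following classical facts. The function $d_D$ is at least the distance to $\partial D$, it is $1$-Lipschitz along paths in $D$, and $-\log d_D$ is plurisubharmonic. Bounded holomorphic functions on $D$ continue, with the same bound, to the ball $B(x,d_D(x))$, so Cauchy's estimates hold with this radius. We write $d=d_\Omega$.

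The next lemma is our substitute for pseudoconvexity. The use of inward translations in its proof comes from the construction of bounded exhaustion functions, as in \cite{De}.

\begin{lem}\label{L:H}
For each $0<\rho<1/2$ there is a constant $C$ with the following property. Let $D\subset\Omega$ be open, $0<\eps<1$, and let $\phi\colon\Delta\to D$ be holomorphic with $\Omega\cap B(\phi(\zeta),\eps)\subset D$ for all $\zeta$. If $d_D\circ\phi\ge\eps$ for $|\zeta|\le\rho$, then $d_D\circ\phi\ge\eps/C$ for $|\zeta|\le1/2$.
\end{lem}

\begin{proof}
Since $\phi$ is bounded, we may pass to a chain of smaller discs and assume that there is a unit vector $e$ with $B(\phi(\zeta)+ye,cy)\subset\Omega$ for all $\zeta$ and $0<y<c$. Take $y=\eps/A$ with $A$ large. The function
\[
u=\log\frac{d_D(\phi+ye)}{cy}
\]
is superharmonic and nonnegative, and $u\ge\log(A-1)$ for $|\zeta|\le\rho$. Hence $u\ge c'\log(A-1)$ for $|\zeta|\le1/2$. There $d_D\circ\phi\ge cy(A-1)^{c'}-y\ge y$, if $A$ is large enough.
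\end{proof}

We shall use three consequences, obtained by iterating the lemma with $D=\Omega$.

First, let $\Omega'$ be smoothly bounded with defining function $r'$, and let $B\Subset\Omega'$ be a ball. Chains of Whitney balls give, uniformly for holomorphic $f\colon\Omega'\to\Omega$,
\begin{equation}\label{E:chain}
d(f(z))\gtrsim r'(z)^C\inf_Bd\circ f .
\end{equation}
If $f$ is biholomorphic, Cauchy's estimate gives $|df(z)^{-1}|\lesssim1/d(f(z))$. Applying this on a Whitney ball, we see that $r\circ f$ also satisfies an estimate of the form \eqref{E:chain}. Thus biholomorphisms preserve polynomial growth of vector fields.

Second, let $\gamma$ map the union of a sector and a disc about its vertex $0$ holomorphically into $\Omega$, the disc going into a fixed compact set. Then, on any smaller sector,
\begin{equation}\label{E:sector}
d(\gamma(\zeta))\gtrsim(2+|\zeta|)^{-C}.
\end{equation}
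For a sector truncated at radius $R$ this holds for $|\zeta|\le R/2$. It holds for all $\imag\zeta\ge0$ if $\gamma$ is defined for $\imag\zeta>-c$.

Third,
\begin{equation}\label{E:limit}
\text{if $\phi_j\colon\Delta\to\Omega$ and $d(\phi_j(0))\to0$, then every limit of $\phi_j$ maps into $M$.}
\end{equation}

\subsection{Proof of Theorem~\ref{T:reg}}
The first two steps use Bell's duality \cite{Be} and a microlocal reflection argument (compare \cite{FL}). The third step divides by the Levi form, using Kohn's weights \cite{Ko} in a maximum principle.

\emph{Step 1: the distribution $a=\theta(X)|_M$ is real.} The boundary value exists because $X$ has polynomial growth. The unitary group $\psi\mapsto(\psi\circ T_t)\det dT_t$ on $L^2(\Omega)$ commutes with the Bergman projection. Its generator $D$ is defined on all smooth $\psi$ vanishing to high order on $M$. By Bell's lemma, every holomorphic polynomial $h$ is the projection of such a $\psi$. So $h$ is in the domain of $D$, and $Dh=Xh+h\dv X$. For two such polynomials, skew-symmetry gives
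\[
0=\langle Dh,k\rangle+\langle h,Dk\rangle=\int_\Omega\dv\big(h\bar k(X+\bar X)\big).
\]
By the divergence theorem on $\{r>\eps\}$, the distribution $\imag a/|dr|$ annihilates all products $h\bar k$. These span a dense subspace of $C^\infty(M)$, so $\imag a=0$.

\emph{Step 2: reflection.} The wave front set of $X|_M$, and hence that of $a$, lies in one half of the characteristic line bundle (see \cite[Ch.~VIII]{BER}). The wave front set of a real distribution is symmetric, so $a$ is smooth. Let $L_1,\dots,L_{N-1}$ be a local frame of $\ker\theta$, write $r_{v\bar L}$ for the complex Hessian, and define a smooth matrix function $\mathcal M$ by
\[
\mathcal Mv=\big(\theta(v),r_{v\bar L_1},\dots,r_{v\bar L_{N-1}}\big).
\]
Since $\bar L_ja=2i\,r_{X\bar L_j}$, the boundary value of $\mathcal MX$ is smooth.

Let $e$ be a constant vector with $\theta(e)\ne0$. Extend $\mathcal M|_M$ to a function $\mathcal M_e$ whose $\bar\partial$-derivative in the direction $e$ is flat on $M$. On the complex lines in this direction, $\mathcal M_eX$ has smooth boundary values and a $\bar\partial$-derivative that is smooth up to the boundary. So $\partial_e^k(\mathcal M_eX)$ is bounded for every $k$. Finitely many operators $\partial_e^k$ span all holomorphic derivatives of order $k$. Since $\mathcal M_e=\mathcal M+O(r)$, we obtain
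\begin{equation}\label{E:div}
|\mathcal M\nabla^kX|\le C_k\Big(1+r|\nabla^kX|+\sum_{l<k}|\nabla^lX|\Big).
\end{equation}

\emph{Step 3: division.} Suppose that $X$ is not smooth. Then for some $k$ the number $p_0=\inf\{p:r^p|\nabla^kX|\text{ is bounded}\}$ exceeds $3$. Put $p=p_0-1/2$ and fix a large $K$. The function
\[
\frac{r^{p+1}}{r+\delta}\,e^{K|z|^2}\,|\nabla^kX|
\]
attains its maximum at a point $z_\delta\in\Omega$. As $\delta\to0$ the maximum tends to infinity. Hence $r(z_\delta)\to0$ and $r|\nabla^kX|(z_\delta)\to\infty$.

On the inward normal from $z_\delta$ we have
\[
|\nabla^kX(z)|\le\big(r(z_\delta)/r(z)\big)^pe^{CK|z-z_\delta|}\,|\nabla^kX(z_\delta)|.
\]
Since $p>2$, integration shows that $|\nabla^lX|\le Cr|\nabla^kX|$ at $z_\delta$ for $l<k$ and small $\delta$, with $C$ independent of $K$. By \eqref{E:div} there is a unit vector $v$ with $|\mathcal Mv|\le Cr$ at $z_\delta$. So there is a unit vector $L\in\ker\theta$ with $|r_{L\bar L}|\le Cr$, again with $C$ independent of $K$.

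On the other hand, $\log|\nabla^kX|$ is plurisubharmonic. The second derivative test at $z_\delta$ in the direction $L$ therefore gives $-r_{L\bar L}\ge Kr/(p+1)$. For large $K$ this is a contradiction. \qed

\section{Positive vector fields and their fixed points}\label{S:pos}

\subsection{Estimates for the flow}
In this subsection $X$ is smooth and positive. Then $a=\theta(X)|_M$ is nonnegative, since the flow of $iX$ cannot leave $\Omega$. Hence $|da|\lesssim a^{1/2}$. For $x\in M$ and $v\in T_xM$ we have $\theta(dX\,v)=da(v)+O(|X|)$, and therefore
\begin{equation}\label{E:glaeser}
|\theta\circ dX|\lesssim a^{1/2}+|X|\quad\text{on }M .
\end{equation}

\begin{lem}\label{L:ode}
If $|u|=1$ and $\imag u\ge1/2$, then $dr(uX)\ge-Cr(|X|+r)$ in $\Omega$. If $X=Q+O(|z-q|^3)$ at $q\in M$, with $Q$ quadratic and $\theta_q\circ Q=0$, then $dr(iX)\ge-Cr(|X|+r|z-q|)$.
\end{lem}

\begin{proof}
Write $z=x+iye$, where $x\in M$, $\theta_x(e)=1$, and $y$ is comparable to $r(z)$. Then
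\[
\theta_z(X(z))=a(x)+iy\,da(e)-\tfrac12y^2\theta_x\big(d^2X(e,e)\big)+O\big(y|X(z)|+y|X(x)|+y^3\big).
\]
The first inequality follows from $a/2-Cya^{1/2}\ge-Cy^2$. For the second, take real parts and use $|X(x)|\lesssim|X(z)|+y|z-q|$.
\end{proof}

Put $\ell(z,\zeta)=\log\big((2+|\zeta|)/r(z)\big)$.

\begin{lem}\label{L:beta}
There is a constant $\beta=\beta(X)\ge0$ such that, for $z\in\Omega$ and $\imag\zeta\ge0$,
\begin{equation}\label{E:beta}
\log|\det dT_\zeta(z)|=-\beta\imag\zeta+O(\ell(z,\zeta)),
\end{equation}
and $\dv X(T_{iy}z)\to i\beta$ as $y\to\infty$. If $\beta=0$, then
\begin{equation}\label{E:escape}
d(T_\zeta z)\lesssim\ell(z,\zeta)^2/\imag\zeta .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{E:sector} and \eqref{E:chain}, $-\log d(T_tz)\lesssim\ell(z,t)$ for real $t$. Cauchy's estimates for $T_t$ and $T_{-t}$ then give \eqref{E:beta} on the real axis. The left side of \eqref{E:beta} is harmonic and bounded above in $\zeta$. So the Herglotz representation gives \eqref{E:beta} with a number $\beta(z)\ge0$. Since $\partial_\zeta\log\det dT_\zeta=\dv X\circ T_\zeta$, we get $\dv X(T_{iy}z)\to i\beta(z)$. Thus $\beta$ is holomorphic and real, and hence constant.

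Let $\beta=0$. The field $X$ extends to a complete field on the envelope of holomorphy. Let $v>0$ be the time for which the flow of $-iX$ exists there. For a complete field on a Stein manifold, $-v$ is plurisubharmonic \cite[\S2]{Fo}. By Liouville's theorem, $v$ is finite where $X\ne0$.

Put $x=T_\zeta z$, $\ell=\ell(z,\zeta)$ and $s=\min(d(x),c)$. We may assume $s\ge1/(2+|\zeta|)$. By \eqref{E:beta}, $T_\zeta(\Omega)$ contains $B(x,e^{-C\ell})$, and $v\ge\imag\zeta$ on this ball. Superharmonicity on the lines through $x$ gives $v\gtrsim\imag\zeta/\ell$ on the ball $B(x,s/2)$ in the envelope. That ball contains a ball in $\Omega$ whose radius and distance from $M$ are $\gtrsim s$. Harmonic measure on parallel inward complex lines now gives $v\gtrsim s\imag\zeta/\ell$ on a ball of radius $cs$ in a fixed compact subset of $\Omega$. A last application of superharmonicity gives $v\gtrsim s\imag\zeta/\ell^2$ at a fixed point where $v$ is finite. This proves \eqref{E:escape}.
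\end{proof}

\subsection{Rescaling}\label{ss:scale}
Assume that $\Aut(\Omega)$ is noncompact. By Cartan's theorem there are automorphisms $f_j$ converging to a holomorphic map $h\colon\Omega\to M$. Fix a closed ball $B\subset\Omega$ with center $o$, and put
\[
\delta_j=\min_Bd\circ f_j,\qquad L_j=\delta_j\,(df_j)^{-1}.
\]
We have $\delta_j\to0$, because $\det df_j\to0$. By \eqref{E:chain}, $|L_j|\lesssim r^{-C}$, and $r\circ f_j\gtrsim\delta_j$ on compact sets. Passing to a subsequence, we have $L_j\to L$, where $L$ has polynomial growth and $L\,dh=dh\,L=0$.

For $e\in\C^N$, the flow of $L_je$ is
\[
\Phi^j_\zeta(z)=f_j^{-1}\big(f_j(z)+\delta_j\zeta e\big).
\]
Suppose that these maps are eventually defined on each compact subset of a domain in $\Omega\times\C$ that meets $\{\zeta=0\}$. By Vitali's theorem they converge there. By Hurwitz's theorem the limit has nonvanishing Jacobian in $z$, so it takes values in $\Omega$ and is the flow of $Le$. In particular,
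\begin{equation}\label{E:half}
\text{the orbit of $Le$ through $z$ is defined when }\imag\big(\zeta\,\theta_{h(z)}(e)\big)\ge0 .
\end{equation}

At some $z_j\in B$ we have $r(f_j(z_j))\lesssim\delta_j$. If $\theta(e)=1$ at a limit point of $f_j(z_j)$, then the orbit of $-iL_je$ through $z_j$ leaves every compact set in bounded time. Hence $Le\not\equiv0$ for such $e$.

\begin{lem}\label{L:subexp}
Let $\theta_{h(o)}(e)=1$, and let $\Phi_\zeta$ be the flow of $Le$. Then $-\log|\det d\Phi_{iy}(o)|\lesssim\log^2y$ as $y\to\infty$.
\end{lem}

\begin{proof}
Fix a small $\alpha>0$, and let $S=\{\imag\zeta>\alpha|\zeta|\}$ and $S_j=S\cap\{|\zeta|<\delta_j^{-1/2}\}$. There is a neighborhood $W$ of $h(o)$ such that, for large $j$ and all $\zeta\in S_j$, the map $\Phi^j_\zeta$ is defined on $D_j=f_j^{-1}(\Omega\cap W)$.

Put $\gamma_j(\zeta)=\Phi^j_\zeta(o)$. By \eqref{E:sector}, applied in a larger sector, $d(\gamma_j(\zeta))\gtrsim(2+|\zeta|)^{-C}$ on $S_j$. By Cauchy's estimate for $f_j$, the set $D_j$ contains all points of $\Omega$ within distance $c\,d(\gamma_j(\zeta))$ of $\gamma_j(\zeta)$. We may therefore iterate Lemma~\ref{L:H} with $D=D_j$, and find $d_{D_j}(\gamma_j(\zeta))\gtrsim(2+|\zeta|)^{-C}$. Cauchy's estimates now show that the harmonic function $U_j(\zeta)=-\log|\det d\Phi^j_\zeta(o)|$ satisfies
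\begin{equation}\label{E:mono}
|U_j|\lesssim\log(1/\delta_j),\qquad U_j(\zeta+\zeta')\ge U_j(\zeta)-C\log(2+|\zeta|)\quad(\zeta,\zeta'\in S_j).
\end{equation}

Let $I_j(y)=U_j(2iy)-U_j(iy)$. We claim that there is a $K$ such that, for $K\le y\le\delta_j^{-1/4}$,
\begin{equation}\label{E:double}
I_j(y)\ge K\log y\quad\Longrightarrow\quad I_j(2y)\ge\tfrac54I_j(y).
\end{equation}
If not, take counterexamples with $K\to\infty$, and consider $V(\zeta)=(U_j(y\zeta)-U_j(iy))/I_j(y)$. By \eqref{E:mono} and Harnack's inequality, these functions are locally bounded on $i+S$, and the differences $V(\zeta+i)-V(\zeta)$ are locally bounded on $S$. So a subsequence converges on $S$ to a harmonic function $V$. It satisfies $V(i)=0$ and $V(2i)=1$, and it is nondecreasing in every direction of $S$. The holomorphic function $2i\,\partial V/\partial\zeta$ thus has argument $O(\alpha)$. For small $\alpha$ it is nearly constant on $[i,4i]$, whence $V(4i)-V(2i)\ge3/2$. This proves the claim.

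Suppose that the hypothesis of \eqref{E:double} held for one large $y$ and infinitely many $j$. By iteration, $U_j$ would reach a positive power of $1/\delta_j$, contrary to \eqref{E:mono}. Hence $\lim_jI_j(y)\le K\log y$ for all large $y$, and the lemma follows by summation.
\end{proof}

If $h$ is constant, then \eqref{E:half}, Theorem~\ref{T:reg} and Lemma~\ref{L:subexp} show that $X=Le$ is smooth and positive, with $\beta(X)=0$.

\subsection{Boundaries without discs}

\begin{prop}\label{P:N}
If $\Aut(\Omega)$ is noncompact and $M$ contains no analytic disc, then there are $X$ and $q$ as in Theorem~\ref{T:key}.
\end{prop}

\begin{proof}
Here $h$ is constant, so we have a smooth positive $X$ with $\beta=0$. Let $\gamma(\zeta)=T_\zeta(o)$. Let $I(x)$ be the closed convex hull of the vectors $\phi'(0)$, where $\phi\colon\Delta\to\Omega$ is holomorphic and $\phi(0)=x$. By \eqref{E:escape} and \eqref{E:limit}, $I(\gamma(\zeta))$ shrinks to $0$ as $\zeta\to\infty$ in the sector $\imag\zeta\ge|\zeta|/2$. In particular $X(\gamma(\zeta))=o(1/|\zeta|)$ there. Integrating Lemma~\ref{L:ode} along rays, we get $r(\gamma(\zeta))\gtrsim1/|\zeta|$ for large $\zeta$ in the sector.

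Put $Y(\zeta)=dT_\zeta(o)^{-1}$. Since $T_t$ is an automorphism and $T_{iy}$ is a self-map, the balanced convex body $Y(\zeta)I(\gamma(\zeta))$ depends only on $y=\imag\zeta$ and increases with $y$. Call it $J(y)$. By \eqref{E:beta} its volume grows at most polynomially. So along a sequence $y\to\infty$ the volumes of $J(2y)$ and $J(y)$ are comparable, and then $J(2y)\subset CJ(y)$.

For such $y$, a unit vector $v$, and $|\zeta-iy|\le y/2$, the lower bound on $r$ gives $Y(\zeta)v\in CyJ(y)$. By Cauchy's formula, $Y'(iy)v\in CJ(y)$. Since $Y'=-Y\,dX(\gamma)$, this says that $dX(\gamma(iy))v\in C\,I(\gamma(iy))$. Thus $X$ and $dX$ vanish at any limit point $q$ of these $\gamma(iy)$.
\end{proof}

\subsection{Dimension two}

\begin{prop}\label{P:two}
If $N=2$ and $\Aut(\Omega)$ is noncompact, then there are $X$ and $q$ as in Theorem~\ref{T:key}.
\end{prop}

At a zero $x\in M$ of a smooth tangent field, $\theta_x$ is an eigencovector of the linear part. We call its eigenvalue the \emph{normal} one. For a positive field it is $0$, by \eqref{E:glaeser}. Let $\mathcal N(X)$ be the compact set of zeros of $X$ on $M$ at which $dX$ is nilpotent. The proposition follows from the next two lemmas.

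\begin{lem}
If $N=2$ and $\Aut(\Omega)$ is noncompact, there is a smooth positive field $X$ with $\mathcal N(X)\ne\emptyset$.
\end{lem}

\begin{proof}
If $X$ is smooth and positive with $\beta=0$, then $X$, $\dv X$ and $d$ tend to $0$ along $T_{iy}(o)$, so $\mathcal N(X)\neq\emptyset$. This settles the case of constant $h$.

Let $h$ be nonconstant. The germ of $h$ at any point maps into the formal Segre curve of the image point. That curve is nonsingular. Since it contains a convergent curve lying in $M$, it is convergent and lies in $M$. Let $w$ be a local holomorphic defining function for it, and let $e$ be a constant vector transversal to it. The functions
\[
\nu_j=\frac{\theta_h(e)}{dw_h(e)}\;w\circ f_j
\]
have no zeros, are independent of the choices up to factors $1+o(1)$, and satisfy $r\circ f_j=\imag\nu_j+o(|\nu_j|)$. Locally, $\nu_j/\theta_h(e)$ is holomorphic and omits a sector. By Harnack's inequality, a subsequence of $\nu_j/|\nu_j(o)|$ converges to a nowhere vanishing function $\nu$ on $\Omega$ with $\imag\nu\ge0$. The same inequality on Whitney balls shows that $\nu$ has polynomial growth. Put
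\[
Z=g\,Le,\qquad g=\nu/\theta_h(e).
\]
Since $L\,dh=0$, the field $Z$ does not depend on $e$. It is holomorphic, has polynomial growth, and is not identically zero. Note also that $h$ is constant on the orbits of $Le$.

\emph{Case A: $\imag\nu\equiv0$.} Replace $\nu$ by $|\nu|$. On each orbit of $Le$ the function $g$ has constant argument, so it is constant. By \eqref{E:half}, $Z$ is positive, and by Theorem~\ref{T:reg} it is smooth. Its flow is $z\mapsto\Phi_{g(z)\zeta}(z)$. Because $(Le)g=0$, the dependence of $g$ on $z$ does not affect the Jacobian. So $\beta(Z)=0$ by Lemma~\ref{L:subexp}, and we are done.

\emph{Case B: $\imag\nu\not\equiv0$.} On some ball $r\circ f_j\gtrsim|\nu_j|$, so $|\nu_j|$ is comparable to $\delta_j$ on compact sets, by \eqref{E:chain}. We may thus take $\nu=\lim\nu_j/\delta_j$. Then $\imag\nu>0$ everywhere, and $(Le)g=1$. By \S\ref{ss:scale}, the flow of $Le$ is defined as long as $\imag(\nu+\zeta\theta_h(e))>0$. The flow of $Z$ multiplies $g$ by $e^\zeta$. Hence $Z$ is complete, and each of its orbits is defined on the strip $-\arg\nu<\imag\zeta<\pi-\arg\nu$.

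The fields $Z_j=(f_j)_*Z$ are complete and of polynomial growth. So they lie in the finite-dimensional space of smooth complete fields, on which we fix a norm. We have
\begin{equation}\label{E:Zj}
Z_j\circ f_j\to dh\,Z=0,\qquad (Z_jw)\circ f_j=\delta_j\big(g\,dw_h(e)+o(1)\big).
\end{equation}

Suppose first that a subsequence of $Z_j$ converges to a field $Z'$. Then $Z'$ vanishes on $h(\Omega)$. Applying $L_je$ to the second formula in \eqref{E:Zj}, we see that its normal eigenvalue there is $1$. So the flow of $-Z'$ carries points near $h(o)$ to nearby points of $h(\Omega)$ as $t\to\infty$. By Vitali's theorem this flow converges on all of $\Omega$, to a nonconstant map $h'\colon\Omega\to M$. The closure of $h'(\Omega)$ consists of zeros of $Z'$ with normal eigenvalue $1$, since $\dv Z'\circ h'\equiv1$ and the eigenvalue along the curve is $0$. Let $x$ be a point of this closure farthest from the origin. The stable manifold of $x$, for a smooth extension of $-Z'$, is transversal to $M$ and so meets $\Omega$. Hence $x\in h'(\Omega)$, contrary to the maximum principle.

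Therefore $\|Z_j\|\to\infty$. Let $X$ be a limit of $Z_j/\|Z_j\|$. At a point where the strip for $Z_j$ is symmetric about $\R$, Cauchy's estimate gives $|Z_j|\lesssim1$. For large $j$ such points avoid any given compact subset of the connected set $\{X\ne0\}$. After passing to a subsequence and possibly changing the sign, the strips of $Z_j/\|Z_j\|$ therefore exhaust the upper half-plane. By Hurwitz's theorem, as before, $X$ is positive. It vanishes on the curve $h(\Omega)$ by \eqref{E:Zj}, so $h(\Omega)\subset\mathcal N(X)$.
\end{proof}

We shall use formal normal coordinates $(z,w)$ at a point $q\in M$, in which $\Omega$ is given by
\begin{equation}\label{E:normal}
\imag w>\phi(z,\bar z,\real w),\qquad\phi(z,0,s)=\phi(0,\bar z,s)=0 ;
\end{equation}
see \cite{BER}. Let $X=F\cdot\partial_z+G\,\partial_w$ be tangent to $M$. Setting $\bar z=0$ and $\bar w=w$ in the tangency equation gives
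\begin{equation}\label{E:G}
G(z,w)=\bar G(0,w)+2i\,\phi_{\bar z}(z,0,w)\cdot\bar F(0,w).
\end{equation}
This holds in every dimension. It is the infinitesimal form of the identity for the transversal component in \cite[\S3.2]{ELZ}.

\begin{lem}
Let $N=2$, let $X$ be smooth and positive, and let $q$ be a point of $\mathcal N(X)$ farthest from the origin. Then no analytic disc in $M$ passes through $q$, and $dX(q)=0$.
\end{lem}

\begin{proof}
Let $\psi\colon\Delta\to M$ be holomorphic with $\psi(0)=q$. The Taylor coefficients of $T_t\circ\psi$ are bounded. They are also polynomials in $t$, because $dX(q)$ is nilpotent. Hence $X\circ\psi=0$, so $\psi$ maps into $\mathcal N(X)$. By the maximum principle, $\psi$ is constant.

Suppose that $dX(q)\neq0$. In normal coordinates this means that $b=F_w(0)\ne0$, while $F(z,0)=O(z^2)$ and $G(0,w)=O(w^2)$.

\emph{Case A: $q$ is of finite type $k$.} Give $z$ and $w$ the weights $1$ and $k$. The lowest part $P(z)$ of $\phi$ has degree $k$ and no harmonic terms. If $F(z,0)=\alpha z^n+\cdots$ with $\alpha\ne0$ and $2\le n<k$, then \eqref{E:G} and tangency give $\real(\alpha z^nP_z)=0$. This is impossible, as the term of highest degree in $z$ cannot cancel. So the lowest part of $X$ is $(\alpha z^k+bw)\partial_z+\gamma z^{k-1}w\,\partial_w$. The part of $a$ of weight $2k-1$ is then a positive multiple of
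\[
\gamma z^{k-1}w-2iP_z(\alpha z^k+bw),\qquad w=s+iP .
\]
This is nonnegative and affine in $s$, so the coefficient of $s$ vanishes. Then $P_z$ is holomorphic, a contradiction.

\emph{Case B: $q$ is of infinite type.} We first show that $F(z,0)\equiv0$. Otherwise $F(z,0)=\alpha z^n+\cdots$ with $\alpha\ne0$. Fix $\eta>0$, and truncate the coordinate change at so high an order that the discs $\{(z,i\eps):|z|\le\eps^\eta\}$ lie in $\Omega$. Since $dX(q)$ is nilpotent, variation of constants bounds the derivatives of $T_t$ of order at most $n+1$ by $Ct^C$ on the segment from $0$ to $(0,i\eps)$, for $1\le t\le\eps^{-c}$. The exponents depend only on $n$. Hence
\[
\partial_z^n(z\circ T_t)(0,i\eps)=n!\,\alpha t+O(\eps t^C).
\]
By Cauchy's estimate the left side is $O(\eps^{-n\eta})$. For small $\eta$ and $t=\eps^{-2n\eta}$ this is absurd. Together with \eqref{E:G}, we conclude that $X$ and $\dv X$ vanish on the formal curve $\{w=0\}$.

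Now use affine coordinates with the same linear part, keep the notation $X=(F,G)$, and extend $X$ smoothly. The set $\{F=0\}$ is a smooth graph $\Gamma(z)=(z,\gamma(z))$. Put
\[
u=(G,\dv X)\circ\Gamma,\qquad\varrho=r\circ\Gamma,\qquad m(t)=\sup_{|z|\le t}|u|.
\]
The function $u$ is flat at $0$, and $\bar\partial\gamma$ and $\bar\partial u$ are $O(\varrho^2)$. By \eqref{E:glaeser} and Taylor's formula, $|\theta\circ dX|\lesssim|X|^{1/2}+|r|$ on both sides of $M$. The vector $F_w\cdot(1,\gamma_z)$ differs from $\partial X/\partial w$ by $O(|\dv X|+|\varrho|)$. Therefore $|d\varrho|\lesssim|u|^{1/2}+|\varrho|$. By Gronwall's inequality, $|\varrho(z)|\lesssim m(|z|)^{1/2}$, and so $|\bar\partial u|\lesssim m(|z|)$.

We finish with Carleman's argument. Let $S_n=\sup_{|z|\le R}|u|/|z|^n$. The Cauchy transform and the maximum principle, applied to $u/z^n$, give $S_n\le CR^{-n}+CR\,S_n$. For small $R$ we get $|u|\lesssim(|z|/R)^n$ for all $n$. Thus $u=0$ and $\varrho=0$ near $0$. So $\Gamma$ is an analytic disc in $M$ through $q$, which we have excluded.
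\end{proof}

\section{A normal form at the fixed point}\label{S:nf}

In this section we prove Theorem~\ref{T:key}. Let $Q$ be the quadratic part of $X$ at $q$.

\subsection{Preliminary normalization}
Let $\theta_q(e)=1$ and $x_\eps=q+i\eps e$. For $0\le y\le c/\eps$, the point $T_{iy}x_\eps$ stays within $O(\eps)$ of $q$, where $\dv X=O(\eps)$. So $\beta=0$, by \eqref{E:beta}. By \eqref{E:escape} and the Lipschitz property, $d(x)\to0$ as $x\to q$. Now \eqref{E:limit} and our hypothesis give
\begin{equation}\label{E:small}
\text{discs in $\Omega$ whose centers tend to $q$ converge locally uniformly to $q$.}
\end{equation}

Along a curve in $M$ with tangent $e$ at $q$ we have $a=\theta_q(Q(e))s^2+O(s^3)$. So $\theta_q(Q(e))$ is nonnegative. Being holomorphic in $e$, it is a constant $c_0$; that is, $\theta_q\circ Q=c_0\theta_q^2$.

\begin{lem}
We have $c_0>0$.
\end{lem}

\begin{proof}
Suppose $c_0=0$. At $x_\eps$ we have $|X|\lesssim\eps^2$ and $|\theta(X)|\lesssim\eps^3$, so the Kobayashi length of $X$ is $O(\eps^{3/2})$. This length does not increase under $T_{iy}$, so $|X(T_{iy}x_\eps)|\lesssim\eps^{3/2}$. For $y\le\eps^{-9/8}$ the orbit thus stays within $O(\eps^{3/8})$ of $q$. By the second part of Lemma~\ref{L:ode}, $r\gtrsim\eps$ along it. At $y=\eps^{-9/8}$ this contradicts \eqref{E:escape}.
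\end{proof}

Choose polynomial coordinates $(z,w)$ with $dw=c_0\theta_q$ at $q$, such that \eqref{E:normal} holds up to a high order $m$. By \eqref{E:G}, modulo terms of order $m$,
\begin{equation}\label{E:X}
F=R(z)+wH(z)+w^2F_2(z,w),\qquad G=w^2(1+g(z,w)),
\end{equation}
where $R=O(|z|^2)$, $H=Az+O(|z|^2)$ and $g(0)=0$. We regard $R$ and $H$ as vector fields in $z$. Let $\lambda_j$ be the eigenvalues of $A$, and put $\mu_j=\real\lambda_j$. By a change of $z$ alone, we put $H$ in Poincar\'e--Dulac normal form up to order $m$, with semisimple part $\sum\lambda_jz_j\partial_{z_j}$.

\subsection{The weights}

\begin{prop}\label{P:weights}
We have $0<\mu_j\le1$. If $m$ is large and $z_j$ is given the weight $\mu_j$, then the vector field $R$ has weight at least $2$.
\end{prop}

\begin{proof}
We compare the flow with translations, by letting both act on jets of discs. Fix $k$ with $2\le k\le m-3$. Let $V$ be the space of $k$-jets at $0$ of holomorphic functions vanishing at $0$. For $x\in\Omega$ near $0$ and $f\in V$, let $\|f\|_x$ be the supremum of the moduli of the first $k$ Taylor coefficients of $f(\psi-x)$, over all holomorphic $\psi\colon\Delta\to\Omega$ with $\psi(0)=x$. We abbreviate $\|\cdot\|_{(0,iy)}$ to $\|\cdot\|_y$. These norms have three properties.
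\begin{enumerate}
\item[(i)] $y^k|f|\lesssim\|f\|_y=o(|f|)$ as $y\to0$.
\item[(ii)] For each $\eps>0$ we have $\|\cdot\|_x\le(1+\eps)\|\cdot\|_{x'}$, provided that $x,x'$ are close enough to $0$ and $\imag(w'-w)\ge\eps|x'-x|$.
\item[(iii)] The operator $\cU_\zeta f=f(T_\zeta(x+\cdot)-T_\zeta x)$ satisfies $\|\cU_\zeta f\|_x\le\|f\|_{T_\zeta x}$ for $\imag\zeta\ge0$, with equality for real $\zeta$.
\end{enumerate}
The upper bound in (i) follows from \eqref{E:small}. So does (ii), since a slightly shrunken disc at $x$ can be translated to $x'$ within $\Omega$. We have $\partial_\zeta\cU_\zeta=\cU_\zeta\,\cA(T_\zeta x)$, where $\cA(x)$ is the derivation of $V$ given by $X(x+\cdot)-X(x)$. Put $\cB=\partial_w\cA(0)$.

Call $y$ \emph{good} if $\|\cdot\|_{2y}\le C_0\|\cdot\|_{y/2}$. For nested balanced convex bodies, comparable volumes imply comparable norms. So (i) and (ii) show that there are arbitrarily small good $y$, if $C_0$ is large. In Steps 1 and 2, $y$ tends to $0$ through good values, and operators are measured in $\|\cdot\|_y$.

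\emph{Step 1. We have $\cA(0)=O(y)$, $\cB=O(1)$, $R=O(|z|^3)$, and}
\begin{equation}\label{E:gen}
\cA(yz,yw)=\cA(0)+yw\,\cB+o(y)
\end{equation}
\emph{locally uniformly on $\{\imag w>0\}$.}

In the variables $x/y$ and $\tau=y\zeta$, the flow of $X$ converges to that of $Q$. Let $x/y$ be near $(0,i)$, and let $|\tau|\le c$, $\imag\tau>0$. Then $\cU_\zeta$ is bounded, by (ii) and (iii). Its determinant is comparable to $1$, since the trace of $\cA$ is a multiple of $\dv X=O(y)$. So $\cU_\zeta^{-1}$ is bounded too. By Cauchy's estimate at $\tau=ic/2$, the function $y^{-1}\cA(y\,\cdot)$ is bounded on a fixed ball. By (i), it differs by $O(y)$ from its Taylor polynomial
\[
\sum_{|\alpha|\le k+1}y^{|\alpha|-1}(z,w)^\alpha\cA_\alpha .
\]
Hence all coefficients $y^{|\alpha|-1}\cA_\alpha$ are bounded. This gives the first two assertions.

In particular, $\|F_j\|_y=\|\cA(0)z_j\|_y=o(y)$. Testing on the discs $\zeta\mapsto(c\sqrt y\,\zeta v,iy)$, we find that $R$ has no quadratic terms. So the flow of $Q$ is affine in $z$. The preceding argument therefore bounds $y^{-1}\cA(yz,yw)$ for $w$ in a fixed disc and $z$ in an arbitrarily large ball, by a constant independent of that ball. Thus the coefficients of all monomials involving $z$ tend to $0$.

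It remains to treat the monomials $w^l$, $l\ge2$. Let $v$ be a polynomial field vanishing at $0$, and let $\psi$ be a disc centered at $x=(0,iy)$. By \eqref{E:small}, for any fixed $K$ and small $y$, the maps
\[
\psi+\sigma y\,v(\psi-x)+(0,iy),\qquad|\sigma|\le K,
\]
send $\frac12\Delta$ into $\Omega$. Cauchy's estimate in $\sigma$ shows that the derivation $v$ has norm $o(1/y)$. This applies to each $\cA_\alpha$, and \eqref{E:gen} follows.

\emph{Step 2. For every fixed $K>0$, uniformly in $f$,}
\begin{equation}\label{E:self}
\|f\|_{K^2y}=(1+o(1))\,\|K^{\cB}f\|_y .
\end{equation}

Start at $x=y(0,S+i)$, with $S$ large and real, and follow the real flow up to the rescaled time $\tau=(1-1/K)/S$. In the limit $y\to0$, the rescaled $w$ solves $dw/d\tau=w^2$. It ends at $KS+iK^2+O(1/S)$, and $\int w\,d\tau=\log K+O(1/S)$. By Step 1, $\cU=K^\cB+O(1/S)+o(1)$. By (iii), the norm at the endpoint is $f\mapsto\|\cU f\|_x$. By (ii), $\|\cdot\|_{K^2y}$ lies, up to factors close to $1$, between the endpoint norms for slightly smaller and slightly larger values of $K$. Hence $\|f\|_{K^2y}$ is close to $\|K^\cB f\|_x$. Comparing this with the case $K=1$, and letting $y\to0$ and then $S\to\infty$, we obtain \eqref{E:self}.

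\emph{Step 3: iteration.} By \eqref{E:self}, the volumes of the unit balls of $\|\cdot\|_{y/8}$ and $\|\cdot\|_{y/2}$ have ratio $|\det2^\cB|^2+o(1)$. This number does not depend on $C_0$. So if $C_0$ is large and $y$ is small and good, then $y/4$ is good. By induction,
\[
\|f\|_{4^{-n}y}=e^{o(n)}\|2^{-n\cB}f\|_y,\qquad\big\|2^{-n\cB}\cA(0)2^{n\cB}\big\|\le4^{-n}e^{o(n)} .
\]
Thus $\cA(0)$ raises the real parts of the eigenvalues of $\cB$ by at least $2$. By \eqref{E:X}, both operators preserve the ideal $(w)$, and they act on $V/(w)$ as $R$ and $H$, respectively. So the terms of $R$ of degree at most $k$ have weight at least $2$. The tangential discs of Step 1 show that $\|f\|_y\gtrsim\sqrt y$ whenever $f_z(0)\ne0$. This gives $\mu_j\le1$.

\emph{Step 4: $\mu_j>0$.} Choose $\gamma\in(3/4,1)$ different from all $\mu_j$. We look for an orbit of $iX$, with time variable $y\to\infty$, such that $|z|\le y^{-\gamma}$ and $|u|\le y^{-3/2}$, where $u=w-i/y$. This region lies in $\Omega$, and in it
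\[
y\,z'=-Az+O(y^{-1}),\qquad y\,u'=-2u+O(y^{-1-\gamma}).
\]
Variation of constants and Schauder's fixed point theorem give such an orbit. By \eqref{E:small}, $T_{iy}\to q$ locally uniformly, so $dT_{iy}\to0$.

In the unknowns $(\delta z,\,y^{1/2}\delta w)$ and the time $\log y$, the variational equation along this orbit has the matrix $\operatorname{diag}(-A,-3/2)+O(y^{-1/4})$. An exponentially small perturbation of a constant linear system has a solution asymptotic to each exponential solution of that system \cite[Ch.~X]{Ha}. If some $\mu_j\le0$, we would get a solution with $\delta z\not\to0$, a contradiction.

Finally, take $k>3/\min\mu_j$. Then the terms of $R$ of degree greater than $k$ also have weight at least $2$.
\end{proof}

\subsection{The basic equation}
We take $m$ so large that terms of order $m$ have weight greater than $10$. Then $H$ may be taken to be a polynomial field of weight $0$. Give $w$ and $s=\real w$ the weight $1$. By Proposition~\ref{P:weights},
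\begin{equation}\label{E:wE}
X=wE+(\text{terms of weight}>1),\qquad E=w\partial_w+H+w\,b\cdot\partial_z .
\end{equation}
Here $b$ is a constant vector with $b_j=0$ unless $\mu_j=1$. The field $E$ has weight $0$, and its real flow preserves $\{\imag w=0\}$.

\begin{lem}\label{L:basic}
The series $\phi$ and $g$ have weights at least $2$ and $1$, respectively. Their parts $\phi_2=P(z)+sP_1(z)$ and $g_1$ of these weights satisfy
\begin{equation}\label{E:basic}
(E+\bar E)\phi_2=2\phi_2+s\imag g_1\qquad(w=s\in\R).
\end{equation}
\end{lem}

\begin{proof}
Let $r_0=\imag w-\phi$. Tangency means that $(X+\bar X)r_0=\varkappa r_0$ for a smooth $\varkappa$. Restricting to $z=0$ gives $\varkappa=w+\bar w+O(|z|+|w|^2)$.

For the moment, give $w$ the weight $2$, so that $X$ has weight at least $2$. Suppose that the lowest part $P_0(z)$ of $\phi$ has weight $l<2$. Comparing the coefficients of $w$ and $\bar w$ in weight $l+2$, we get $HP_0=\bar HP_0=P_0$. But the eigenvalues of $H+\bar H$ on polynomials of weight $l$ have real part $l$, a contradiction. So $\phi(z,\bar z,0)$ has weight at least $2$.

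We return to the weight $1$ for $w$. By \eqref{E:G}, $g$ has weight at least $1$. The lowest part $\phi_l$ of $\phi$ has weight $l>1$. On $M$ we have $\imag G=\phi_s\real G+2\real(\phi_z\cdot F)$. If $l<2$, the terms of weight $l+1$ in this equation give $(E+\bar E)\phi_l=2\phi_l$, which is again impossible. The terms of weight $3$ then give \eqref{E:basic}.
\end{proof}

\subsection{Construction of the normalization map}\label{ss:map}
We build Fatou coordinates for $X$, as one does for maps tangent to the identity (compare \cite{Hk}). For $-\pi/4<\arg\omega<5\pi/4$, define $(\xi,\omega)$ by
\[
(z,w)=\exp(-(\log\omega)E)(\xi,-1).
\]
Then $\omega=-1/w$ and $wE=\partial_\omega$. Put
\[
p(\xi,\tau)=\int_0^\tau e^\sigma g_1\big(\exp(-\sigma E)(\xi,-1)\big)\,d\sigma,\qquad\Lambda=\big(\xi,\ \omega-p(\xi,\log\omega)\big).
\]
The function $p$ is a polynomial of weight at most $1$ in $\xi$. For bounded $\imag\tau$ it grows at most polynomially in $\tau$. By \eqref{E:wE} and the equation $X\omega=1+g$, there are $\eta,\kappa>0$ such that
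\begin{equation}\label{E:fatou}
X\Lambda=(0,1)+O(|\omega|^{-1-\kappa})\qquad\text{when }|\xi|<3|\omega|^\eta .
\end{equation}

Let $\mathcal P$ be the set of points of $\Omega$ with $|\xi|<|\omega|^\eta$ and $|\omega|$ large. By Lemma~\ref{L:basic}, for small $\eta$ we have $\imag\omega\ge-|\omega|^{1/2}$ on $\mathcal P$. Also, $\mathcal P$ contains all points with $\xi$ bounded, $\omega$ large and $\imag\omega\ge|\omega|/2$. By \eqref{E:fatou}, the forward orbit of $iX$ through a point of $\mathcal P$ stays in the region where that estimate holds. So the limit
\[
\Psi(x)=\lim_{y\to\infty}\big(\Lambda(T_{iy}x)-(0,iy)\big)
\]
exists on the open set $\Omega'$ of all points whose forward orbit meets $\mathcal P$. It satisfies $X\Psi=(0,1)$, and $\Psi=\Lambda+O(|\omega|^{-\kappa})$ on $\mathcal P$.

\begin{lem}
We have $\Omega'=\Omega$, and $\Psi$ is injective.
\end{lem}

\begin{proof}
Suppose $\Omega'\ne\Omega$. Then there is an open ball in $\Omega'$, relatively compact in $\Omega$, with a boundary point $x\notin\Omega'$. On every smaller concentric ball and for every $\eps>0$, we have
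\[
z_j\circ T_{iy}=O(y^{-\mu_j+\eps}),\qquad w\circ T_{iy}-i/y=O(y^{-2+\eps}).
\]
These functions are holomorphic and uniformly bounded on $\Omega$. By the three circles theorem, the same estimates hold at $x$ with $2\eps$ in place of $\eps$. Hence $T_{iy}x\in\mathcal P$ for large $y$, a contradiction. Finally, $\Psi$ is a nondegenerate limit of injective maps, so it is injective.
\end{proof}

The image of $\Psi$ can be computed at either end of the real orbits. Define
\[
\Pi^+(\xi)=\phi_2(\xi,-1),\qquad\Pi^-(\xi)=\phi_2\big(\exp(-i\pi E)(\xi,-1)\big)-\imag p(\xi,i\pi).
\]

\begin{lem}\label{L:ends}
For either choice of sign, $\Psi(\Omega)=\{\imag\omega>\Pi^\pm(\xi)\}$. In particular, $\Pi^+=\Pi^-$.
\end{lem}

\begin{proof}
By \eqref{E:basic}, the function $e^{2\tau}\phi_2(\exp(-\tau E)(\xi,-1))-\imag p(\xi,\tau)$ is constant in $\tau$ on $\R$ and on $\R+i\pi$. Its values there are $\Pi^+$ and $\Pi^-$. For real $t$, let $x_t(\xi,\omega)\in\C^N$ be the point at which $\Lambda=(\xi,\omega+t)$. It follows from Lemma~\ref{L:basic} that, locally uniformly,
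\begin{equation}\label{E:ends}
t^2\,r_0(x_t(\xi,\omega))\to\imag\omega-\Pi^\pm(\xi)\qquad(t\to\pm\infty).
\end{equation}

Near a point where the right side is positive, $x_t$ maps into $\mathcal P$, and $\Psi\circ T_{-t}\circ x_t$ tends to the identity. So that point lies in $\Psi(\Omega)$.

Conversely, let $\Psi(x)=(\xi,\omega)$, and let $|t|$ be large. The value $(\xi,\omega+t+i|t|)$ is taken by $\Psi$ at a point of $\mathcal P$. By injectivity, this point is $T_{t+i|t|}x$. Now let $y$ decrease from $|t|$ to $0$. By \eqref{E:fatou}, the point $T_{t+iy}x$ stays in $\mathcal P$, and $\Lambda=\Psi+o(1)$ there. Thus $T_tx=x_t((\xi,\omega)+o(1))$, and \eqref{E:ends} gives $\imag\omega\ge\Pi^\pm(\xi)$. The inequality is strict because $\Psi(\Omega)$ is open.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:key}]
We have $\exp(-i\pi E)(\xi,-1)=(S(\xi)+v,1)$, where $S=\exp(-i\pi H)$ and the constant vector $v$ has components only in the variables of weight $1$. The identity $\Pi^+=\Pi^-$ reads
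\begin{equation}\label{E:monodromy}
P(\xi)-P_1(\xi)=P(S\xi+v)+P_1(S\xi+v)-\imag p(\xi,i\pi).
\end{equation}
By \eqref{E:normal}, every monomial $z^\alpha\bar z^\beta$ in $P$ or $P_1$ has $\alpha\neq0$ and $\beta\ne0$. The semisimple part of $S$ multiplies this monomial by $e^{-i\pi n}$, where $n=\lambda\cdot\alpha-\bar\lambda\cdot\beta$.

The part of \eqref{E:monodromy} of weight $2$ is $P=P\circ S$. So $n\in2\Z$ for each monomial of $P$. Since $|\real n|<2$, we get $n=0$, and hence $\mu\cdot\alpha=\mu\cdot\beta=1$. It follows that $P(S\xi+v)-P(S\xi)$ is pluriharmonic. The polynomial $P_1$ involves no variable of weight $1$. The remaining mixed terms of \eqref{E:monodromy} therefore give $P_1\circ S=-P_1$. For a monomial of $P_1$, the number $n$ would be an odd integer with $|n|<1$. So $P_1=0$, and
\[
\Psi(\Omega)=\{\imag\omega>P(\xi)\}.
\]

If $P(\xi)\le0$ for some $\xi\ne0$, this domain contains the entire curve $\tau\mapsto((e^{\mu_j\tau}\xi_j)_j,\,i)$. That is impossible, as $\Omega$ is bounded. So $P>0$ off the origin. Restricting $P$ to the axes, we see that each $m_j=1/\mu_j$ is an integer. By \eqref{E:cayley}, we obtain a biholomorphism $f\colon\Omega\to\cE$ onto a polynomial ellipsoid.

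It remains to extend $f$ to the boundary. The field $K_0=i(w\partial_w+\sum\mu_jz_j\partial_{z_j})$ generates a circle action on $\cE$. Its pull-back $K$ is positive and has polynomial growth, so it is smooth by Theorem~\ref{T:reg}. Thus the circle acts smoothly on $\ov\Omega$. Each component $f_l$ of $f$ is an eigenfunction of this action. Choose a polynomial with the same jet as $f_l$, to high order, at $f^{-1}(0)$. Its Fourier component of the same frequency is smooth on $\ov\Omega$. That component equals $f_l$, because on $\cE$ the eigenfunctions of a given frequency are polynomials of bounded degree. So $f$ is smooth on $\ov\Omega$.

The field $K_0$ is nowhere complex tangent to $\partial\cE$, so $K$ is nowhere complex tangent to $M$. Hence $\exp(iK)$ embeds $\ov\Omega$ in $\Omega$. The formula $f=\exp(-iK_0)\circ f\circ\exp(iK)$ now shows that $f$ is a diffeomorphism of the closures.
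\end{proof}

\section{The two ends of a parabolic orbit: an example}\label{S:ex}

One might expect the term $sP_1$ in Lemma~\ref{L:basic} to be ruled out by the tangency equation alone. It is not. Consider the real-analytic hypersurface of infinite type
\[
\imag w=(\real w)\,\frac{|z|^2}{\sqrt{1-|z|^4}}
\]
near the origin of $\C^2$. It belongs to the class of blow-ups of the quadric studied in \cite{Kw} and \cite[\S5]{ELZ}. It is preserved by the local automorphisms
\[
T_t(z,w)=\Big(\frac z{\sqrt{1-tw}},\ \frac w{1-tw}\Big),\qquad t\in\R,
\]
whose generator is $X=w(w\partial_w+\frac12z\partial_z)$. Indeed, put $\omega=-1/w$ and $\xi=z\omega^{1/2}$. Then $X=\partial_\omega$, and the two halves $\pm\real\omega>0$ of the hypersurface are given by $\imag\omega=\mp|\xi|^2$.

The field $iX$ points weakly to one side of the hypersurface. The field $X$ has the form \eqref{E:wE} with $\mu=1/2$, and \eqref{E:basic} holds with $P=0$ and $P_1=|z|^2$. But $\Pi^+=-|\xi|^2$ and $\Pi^-=|\xi|^2$ are different. So the identity in Lemma~\ref{L:ends} fails for this germ. For a bounded domain it holds because every orbit that leaves the fixed point at one end comes back at the other.

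\begin{thebibliography}{BER}
\bibitem[BER]{BER} M.~S. Baouendi, P.~Ebenfelt and L.~P. Rothschild, \emph{Real submanifolds in complex space and their mappings}, Princeton Univ. Press, 1999.
\bibitem[BP1]{BP1} E.~Bedford and S.~Pinchuk, Domains in $\C^2$ with noncompact holomorphic automorphism groups, \emph{Math. USSR-Sb.} 63 (1989), 141--151.
\bibitem[BP2]{BP2} E.~Bedford and S.~Pinchuk, Domains in $\C^{n+1}$ with noncompact automorphism group, \emph{J. Geom. Anal.} 1 (1991), 165--191.
\bibitem[BP3]{BP3} E.~Bedford and S.~Pinchuk, Convex domains with noncompact automorphism groups, \emph{Russian Acad. Sci. Sb. Math.} 82 (1995), 1--20.
\bibitem[BP4]{BP4} E.~Bedford and S.~Pinchuk, Domains in $\C^2$ with noncompact automorphism groups, \emph{Indiana Univ. Math. J.} 47 (1998), 199--222.
\bibitem[Be]{Be} S.~Bell, Biholomorphic mappings and the $\bar\partial$-problem, \emph{Ann. of Math.} 114 (1981), 103--113.
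\bibitem[De]{De} J.-P. Demailly, Mesures de Monge--Amp\`ere et mesures pluriharmoniques, \emph{Math. Z.} 194 (1987), 519--564.
\bibitem[DF]{DF} K.~Diederich and J.~E. Forn\ae ss, Pseudoconvex domains with real-analytic boundary, \emph{Ann. of Math.} 107 (1978), 371--384.
\bibitem[ELZ]{ELZ} P.~Ebenfelt, B.~Lamel and D.~Zaitsev, Degenerate real hypersurfaces in $\C^2$ with few automorphisms, arXiv:math/0605540.
\bibitem[Fo]{Fo} F.~Forstneri\v c, Actions of $(\R,+)$ and $(\C,+)$ on complex manifolds, \emph{Math. Z.} 223 (1996), 123--153.
\bibitem[FL]{FL} S.~F\"urd\"os and B.~Lamel, Regularity of infinitesimal CR automorphisms, \emph{Internat. J. Math.} 27 (2016).
\bibitem[GK]{GK} R.~E. Greene and S.~G. Krantz, Techniques for studying automorphisms of weakly pseudoconvex domains, in \emph{Several complex variables (Stockholm, 1987/1988)}, Princeton Univ. Press, 1993, 389--410.
\bibitem[Hk]{Hk} M.~Hakim, Analytic transformations of $(\C^p,0)$ tangent to the identity, \emph{Duke Math. J.} 92 (1998), 403--428.
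\bibitem[Ha]{Ha} P.~Hartman, \emph{Ordinary differential equations}, Wiley, 1964.
\bibitem[IK]{IK} A.~V. Isaev and S.~G. Krantz, Domains with non-compact automorphism group: a survey, \emph{Adv. Math.} 146 (1999), 1--38.
\bibitem[KK]{KK} K.-T. Kim and S.~G. Krantz, Complex scaling and domains with non-compact automorphism group, \emph{Illinois J. Math.} 45 (2001), 1273--1299.
\bibitem[Ko]{Ko} J.~J. Kohn, Global regularity for $\bar\partial$ on weakly pseudo-convex manifolds, \emph{Trans. Amer. Math. Soc.} 181 (1973), 273--292.
\bibitem[Kw]{Kw} R.~T. Kowalski, A hypersurface in $\C^2$ whose stability group is not determined by 2-jets, arXiv:math/0107170.
\bibitem[Kr]{Kr} S.~G. Krantz, The Greene--Krantz conjecture in dimension two, arXiv:1307.5350.
\bibitem[Ro]{Ro} J.-P. Rosay, Sur une caract\'erisation de la boule parmi les domaines de $\C^n$ par son groupe d'automorphismes, \emph{Ann. Inst. Fourier} 29 (1979), 91--97.
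\bibitem[Wo]{Wo} B.~Wong, Characterization of the unit ball in $\C^n$ by its automorphism group, \emph{Invent. Math.} 41 (1977), 253--257.
\bibitem[Z1]{Z1} A.~Zimmer, Characterizing domains by the limit set of their automorphism group, arXiv:1506.07852.
\bibitem[Z2]{Z2} A.~Zimmer, The automorphism group and limit set of a bounded domain I: the finite type case, arXiv:1712.10249.
\end{thebibliography}

\end{document}
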